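\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=22mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Colouring $\ell_p$-spaces: the base two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that, for every positive integer $p$, at least $(2+o(1))^n$ colours are needed to colour $\R^n$ without a monochromatic pair at $\ell_p$-distance one. The previous bases were $1.365$ for the Manhattan norm and $1.207$ for $p\ge3$. Thus none of these norms is exponentially easier to colour than the maximum norm. Combined with known upper bounds, this shows that the exponential base tends to $2$ as $p$ tends to infinity through the integers. The lower bound also holds in $\Q^n$ and for the fractional chromatic number. Our method finds distances close to one by analytic continuation along a family of random reflections, and makes them exact by a switching argument.
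\end{abstract}

\section{Introduction}
Write $\ell_p^n$ for $\R^n$ with the norm $(\sum_i|x_i|^p)^{1/p}$. Let $\chi(\ell_p^n)$ be the least number of colours in a colouring of this space in which points at distance one have different colours, and put
\[
 \underline b_p=\liminf_{n\to\infty}\chi(\ell_p^n)^{1/n},\qquad
 \overline b_p=\limsup_{n\to\infty}\chi(\ell_p^n)^{1/n}.
\]
Estimating these bases is the high-dimensional Nelson--Hadwiger problem for the $\ell_p$ norms. The only case in which they are known is that of the maximum norm, where $\chi(\ell_\infty^n)=2^n$. For a survey, see Swanepoel~\cite[Section~5.2]{Swanepoel}.

The Euclidean case has received the most attention. Larman and Rogers~\cite{LR} proved $\overline b_2\le3$. Frankl and Wilson~\cite{FW} established exponential growth, with $\underline b_2\ge1.207\ldots$, and Raigorodskii~\cite{Rai00} raised the base to $1.239\ldots$. Recently Davies~\cite{Davies} proved $\underline b_2\ge2$. He bounds the density of measurable sets avoiding distance one, and then shows that measurability can be dropped. The second step relies on rotations and on the arithmetic of quadratic forms.

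Much less is known for $p\ne2$. The Frankl--Wilson graphs have their vertices in $\{0,1\}^n$, so they give $\underline b_p\ge1.207\ldots$ for every $p$. For $2<p<\infty$ we know of no better bound. The Manhattan norm was studied by F\"uredi and Kang~\cite{FK} and by Raigorodskii~\cite{Rai04}, who proved $\underline b_1\ge1.365$ by the linear-algebraic method. In the other direction, Kupavskii~\cite{Kup} obtained the base $4$ for every norm, and bases tending to $2$ for the $\ell_p$ norms as $p\to\infty$. For general norms there is no exponential lower bound at all: Alon, Buci\'c and Davies~\cite{ABD} showed that $2n$ colours suffice for a typical norm.

These results leave two questions. Does $\ell_p^n$, and in particular the Manhattan space, need as many colours as $\ell_\infty^n$ on the exponential scale? Is Kupavskii's limiting base $2$ the true one? In this paper we answer both in the affirmative for integer $p$.

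\begin{theorem}\label{thm:main}
Let $p$ be a positive integer and $1<c<2$. For all sufficiently large $N$ there is a finite nonempty set $\mathcal V\subseteq\Q^N$ such that every subset of $\mathcal V$ with at least $c^{-N}|\mathcal V|$ points contains two points at $\ell_p$-distance exactly one. In particular,
\[
 \chi(\ell_p^N)\ge(2+o(1))^N.
\]
\end{theorem}

\begin{corollary}\label{cor:limit}
For integers $p\ge2$,
\[
 2\le\underline b_p\le\overline b_p\le2+O\!\left(\frac{\log p}{p}\right).
\]
\end{corollary}

So $2$ is the largest base that is valid for all positive integers $p$. We do not determine the base for any fixed finite $p$. For non-integer $p$ we obtain the base $2$ only when a short interval of distances is forbidden (Corollary~\ref{cor:interval}). For $p=2$ the theorem gives another proof of Davies's bound.

Our proof has an analytic half and a combinatorial half. In the first, we take a random point near a given dense set and reflect each coordinate with probability $s$. The points of the set nearest to the two resulting points are less than one apart when $s$ is small. When $s$ is close to $1$, they are more than one apart on average. The moments of their distance are bounded holomorphic functions of $s$, and this prevents the distance from jumping over one. The interpolation resembles arguments based on the overlap gap property~\cite{Gamarnik}. The reflections are known in Monte Carlo simulation as overrelaxation~\cite{Neal}, and the underlying measure is an infimum convolution, as in Maurey~\cite{Maurey}.

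The second half corrects the remaining error on a small block of coordinates. Its closest precursor is the forbidden-intersection theorem of Frankl and R\"odl~\cite{FR}. That theorem concerns sets of density $(1-\eps)^m$, whereas we need density $K^{-m}$ with $K$ arbitrarily large. We condition on the last coordinates of one vector and the first coordinates of the other, a device familiar from Csisz\'ar and K\"orner~\cite{CK}. We then use the chain rule and Pinsker's inequality in the manner of Raz~\cite{Raz}.

{\bf Part~I} contains the two halves of the method. Section~\ref{sec:approx} finds distances close to one, and Section~\ref{sec:exact} treats exact distances on a block. {\bf Part~II} combines them to prove Theorem~\ref{thm:main}, and then turns to large $p$ and to intervals of forbidden distances. Throughout, logarithms are natural, $I_M=\{0,\ldots,M-1\}$, and for vectors of any common length we write
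\[
 d(x,y)=\sum_i|x_i-y_i|^p.
\]

\part{The method}

\section{The approximate case: distances close to one}\label{sec:approx}

In this section $p\ge1$ is real, and the distance we seek is $d=n$. Each point carries a short random tail, which will later be the block used for the correction.

\begin{theorem}\label{thm:approx}
Let $0<\kappa<\log2$. There are positive integers $L,h$ such that the following holds with $Q=h^{-1}I_{Lh}$. For every finite $\Omega\subseteq[0,1/h]$ and every $\eta>0$ there is $\theta>0$ with this property for all large $n$. Suppose that $A\subseteq Q^n$, that $|A|\ge e^{-\kappa n}|Q|^n$, that $0\le m\le n$, and that each $x\in A$ is assigned a probability distribution $\xi_x$ on $\Omega^m$. Then there are $x,y\in A$ such that independent $U\sim\xi_x$ and $U'\sim\xi_y$ satisfy
\begin{equation}\label{eq:approx}
 \PP\bigl(|d(x,y)+d(U,U')-n|\le\eta n\bigr)\ge\theta.
\end{equation}
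\end{theorem}

\subsection{Preparation for the approximate bound}

The first lemma says that a slowly varying density is moved far by its quantile reflection.

\begin{lemma}\label{lem:reflect}
Let $f=e^{-\Psi}$ be a probability density on $\R$ with finite first moment, where $\Psi$ is Lipschitz. Let $q\colon(0,1)\to\R$ be its quantile function, and define $R$ by $R(q(u))=q(1-u)$. Then $R$ is an involution preserving the measure $f(t)\,dt$, and
\[
 \int(t-R(t))\,\Psi'(t)f(t)\,dt\ge2.
\]
\end{lemma}

\begin{proof}
The first assertion is clear. Put $J(u)=f(q(u))$. Then $q'=1/J$, and $J'(u)=-\Psi'(q(u))$ almost everywhere. Thus $J$ is Lipschitz, and it tends to zero at $0$ and at $1$. Put $D(u)=q(1-u)-q(u)$ and $S(u)=J(u)+J(1-u)$. The integral equals $\int_0^1DJ'=\int_0^{1/2}DS'$. We have $D(1/2)=0$. As $u\to0$ we have $D(u)S(u)=O(uD(u))\to0$, because the first moment is finite. Integration by parts gives
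\[
 \int_0^{1/2}DS'=\int_0^{1/2}\left(\frac1{J(u)}+\frac1{J(1-u)}\right)\bigl(J(u)+J(1-u)\bigr)\,du\ge2.\qedhere
\]
\end{proof}

The second lemma shows that mass cannot cross a gap. Let $\mathbb D=\{s\in\mathbb C:|s-1/2|<1/2\}$. We use the two-constants theorem~\cite[Section~4.3]{Ransford} in the following form. If a holomorphic function on $\mathbb D$ has modulus at most $C$ everywhere and at most $C'$ on a compact segment, then its modulus at a point $s$ off the segment is at most $(C')^{\omega(s)}C^{1-\omega(s)}$. Here $\omega$ is the harmonic measure of the segment in the slit disc. It tends to $1$ as $s$ approaches any point of the segment.

\begin{lemma}\label{lem:gap}
Let $0<\eta<1$, and let $\pi_s$, $0<s<1$, be compactly supported probability measures on $[0,\infty)$ that give no mass to $(1-\eta,1+\eta)$. Suppose that, for each $k\ge1$, the $k$th moment $M_k(s)$ of $\pi_s$ extends holomorphically to $\mathbb D$ with $|M_k|\le C^k$. If $\pi_s$ is supported in $[0,1-\eta]$ for all small $s$, then this holds for all $s\in(0,1)$.
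\end{lemma}

\begin{proof}
Let $(0,s_*)$ be the largest initial interval on which the conclusion holds, and suppose that $s_*<1$. By continuity, $|M_k|\le(1-\eta)^k$ on $[s_*/2,s_*]$. The two-constants theorem gives
\[
 M_k(s)^{1/k}\le(1-\eta)^{\omega(s)}C^{1-\omega(s)}\qquad(s_*<s<1).
\]
The right side does not depend on $k$, and it is less than $1$ for $s$ near $s_*$. The left side tends to the maximum of the support of $\pi_s$. Hence $\pi_s$ is supported in $[0,1-\eta]$ for $s=s_*$ and for all slightly larger $s$, a contradiction.
\end{proof}

\subsection{Proof of the approximate bound}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
Choose $a>1/2>b>0$ with $\log(1+b/a)>\kappa$, and put $r(\lambda)=\min\{b,1/\lambda-a\}$ for $0<\lambda<1/a$. Then
\[
 \int_0^{1/a}r(\lambda)\,d\lambda=\log(1+b/a).
\]
This identity is the source of the base $2$. Passing to a Riemann sum, choose $\eps,\delta>0$ and an integer $k_0\ge2$ with
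\begin{equation}\label{eq:riemann}
 k_0\eps<1/a,\qquad\sum_{k=2}^{k_0}\eps\,r(k\eps)\ge\kappa+3\delta.
\end{equation}
Take $L$ and $h$ so large that $\log(1+2/(\eps L))\le\delta$, $2/h\le\delta$ and $(2b)^p+h^{-p}<1$.

Suppose that the theorem fails for some $\Omega$ and some $\eta$, which we may take to be less than $1$. Then there is a sequence of examples, with $n\to\infty$, along which the probability in~\eqref{eq:approx} tends to zero uniformly in $x,y\in A$. All limits below are taken along this sequence.

\medskip\noindent\textbf{A measure near $A$.}
Use the normalized norm $\|z\|=(n^{-1}\sum_i|z_i|^p)^{1/p}$, and put
\[
 \rho(z)=\min_{x\in A}\|z-x\|,\qquad
 F(\lambda)=\frac1n\log\int_{\R^n}e^{-\lambda n\rho(z)}\,dz.
\]
Since $n\rho(z)\ge\sum_i\operatorname{dist}(z_i,[0,L])$, we have $F(\eps)\le\log(L+2/\eps)\le\log L+\delta$. The disjoint cubes $x+[0,1/h)^n$, $x\in A$, have total volume at least $(Le^{-\kappa})^n$, and $\rho\le1/h$ on them. As $k_0\eps<2$, this gives $F(k_0\eps)\ge\log L-\kappa-\delta$. Comparison with~\eqref{eq:riemann} yields $\lambda\in\{2\eps,\ldots,k_0\eps\}$ such that
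\[
 F(\lambda-\eps)-F(\lambda)\le\eps r-\delta/k_0,\qquad r:=r(\lambda).
\]
After passing to a subsequence, $\lambda$ does not depend on $n$. Let $Z$ have the law $\nu$ with density proportional to $e^{-\Psi}$, where $\Psi=\lambda n\rho$. The last inequality says that $\E e^{\eps n(\rho(Z)-r)}\le e^{-\delta n/k_0}$. By Markov's inequality,
\begin{equation}\label{eq:rho}
 \PP(\rho(Z)>r)\to0,\qquad(\E\rho(Z)^p)^{1/p}\le r+o(1).
\end{equation}

\medskip\noindent\textbf{Random reflections.}
Let $R_i\colon\R^n\to\R^n$ apply to the $i$th coordinate the reflection of Lemma~\ref{lem:reflect} for the conditional density of that coordinate given all the others. It is an involution preserving $\nu$. Put $v_i(z)=z_i-(R_iz)_i$. Since $\rho$ is $1$-Lipschitz, $\sum_iv_i\,\partial_i\Psi\le\lambda n\|v\|$ almost everywhere. The lemma therefore gives
\[
 2\le\frac1n\sum_i\E\,v_i(Z)\,\partial_i\Psi(Z)\le\lambda\,(\E\|v(Z)\|^p)^{1/p}.
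\]
Fix $s\in(0,1)$. Starting from $Z$, go through $i=1,\ldots,n$ and apply $R_i$ to the current point with probability $s$, independently of everything else. Call the result $Z'$. Every intermediate point has law $\nu$, and coordinate $i$ can change only at step $i$. Hence
\begin{equation}\label{eq:far}
 \E\|Z-Z'\|^p=s\,\E\|v(Z)\|^p\ge s\,(2/\lambda)^p.
\end{equation}
Let $X$ and $X'$ be the points of $A$ nearest to $Z$ and $Z'$, with a fixed rule for ties. Given $Z$ and $Z'$, choose $U\sim\xi_X$ and $U'\sim\xi_{X'}$ independently, and put
\[
 \Delta_s=\frac{d(X,X')+d(U,U')}n\in[0,L^p+1].
\]
By assumption, $\PP(|\Delta_s-1|\le\eta)\to0$ for every $s$.

If $\ell$ reflections were applied, then $Z$ and $Z'$ agree outside $\ell$ coordinates, so
\[
 \|X-X'\|\le\rho(Z)+\rho(Z')+L(\ell/n)^{1/p}.
\]
Choose $s_0>0$ with $(2b+L(2s_0)^{1/p})^p+h^{-p}<1$. By~\eqref{eq:rho} and the law of large numbers,
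\begin{equation}\label{eq:short}
 \PP(\Delta_s\ge1)\to0\qquad(0<s\le s_0).
\end{equation}
On the other hand, \eqref{eq:rho}, \eqref{eq:far} and Minkowski's inequality give $(\E\Delta_s)^{1/p}\ge2s^{1/p}/\lambda-2r-o(1)$. Since $2/\lambda-2r\ge2a>1$, there is $s_1<1$ with
\begin{equation}\label{eq:long}
 \liminf\E\Delta_{s_1}>1.
\end{equation}

\medskip\noindent\textbf{Analytic continuation.}
Composition with $R_i$ is a self-adjoint involution $\mathcal R_i$ of $L^2(\nu)$, and
\[
 \E f(Z)g(Z')=\int f\cdot T(s)g\,d\nu,\qquad
 T(s)=\bigl((1-s)I+s\mathcal R_1\bigr)\cdots\bigl((1-s)I+s\mathcal R_n\bigr).
\]
For complex $s$, each factor is a normal operator with eigenvalues $1$ and $1-2s$. Thus $\|T(s)\|\le1$ on $\mathbb D$.

All coordinates of $(X,U)$ and $(X',U')$ lie in the fixed finite set $\Sigma=Q\cup\Omega$, and
\begin{equation}\label{eq:product}
 |x-y|^p=\sum_{e\in\Sigma}\one_{x=e}\,|e-y|^p\qquad(x,y\in\Sigma).
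\end{equation}
It follows that $\Delta_s^k$ is a linear combination of products $f(X,U)g(X',U')$ with $|f|,|g|\le1$. The absolute values of its coefficients sum to at most $C^k$, where $C=2|\Sigma|L^p$. Averaging over $U$ and $U'$, we see that $\E\Delta_s^k$ is a polynomial in $s$ of modulus at most $C^k$ on $\mathbb D$.

By Montel's theorem, along a subsequence these polynomials converge locally uniformly on $\mathbb D$ for every $k$. For each $s\in(0,1)$ the variables $\Delta_s$ are uniformly bounded and their moments converge, so they converge in law to some $\pi_s$. These measures give no mass to $(1-\eta,1+\eta)$. By~\eqref{eq:short}, they are supported in $[0,1-\eta]$ for $s\le s_0$. Lemma~\ref{lem:gap} now shows that $\pi_{s_1}$ is supported in $[0,1-\eta]$, which contradicts~\eqref{eq:long}.
\end{proof}

\section{Exact distances on a block of coordinates}\label{sec:exact}

In this section $p$ is a positive integer. Let $M=\Gamma^j$ with $j\ge3$. The \emph{label} of $a\in I_M$ is the pair $(\lfloor\Gamma a/M\rfloor,\ a\bmod\Gamma)$ of its first and last digits in base $\Gamma$. The \emph{label word} of a vector is the sequence of labels of its coordinates. Call $U\subseteq I_M^m$ \emph{$(K,\zeta)$-regular} if $|U|\ge(M/K)^m$ and each label word belongs to at most $e^{\zeta m}\Gamma^{-2m}|U|$ vectors of $U$.

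\begin{theorem}\label{thm:exact}
For every $K>1$ there are an even integer $\Gamma\ge2$ and $\zeta>0$ such that, for every $M=\Gamma^j$ with $j\ge3$, there is $\eta>0$ with the following property. Fix $\theta>0$ and let $m$ be large. Let $U,V\subseteq I_M^m$ be $(K,\zeta)$-regular, and suppose that all vectors in $U\cup V$ have coordinate sums of the same parity. Let $X$ and $Y$ be independent and uniform on $U$ and $V$. If $t$ is a multiple of $\Gamma$ and
\[
 \PP(|d(X,Y)-t|\le\eta m)\ge\theta,
\]
then $d(u,v)=t$ for some $u\in U$ and $v\in V$.
\end{theorem}

\subsection{A switching lemma}

Put $\phi(a,b)=|a-b|^p$. For $S,T\subseteq I_M$, let $\Lambda(S,T)$ be the subgroup of $\Z$ generated by the \emph{mixed differences}
\[
 \phi(a,b)-\phi(a',b)+\phi(a',b')-\phi(a,b')\qquad(a,a'\in S,\ b,b'\in T).
\]
It is already generated by those with any one fixed $a\in S$.

Let $X,Y$ be independent random vectors in $I_M^m$, and put $P_t=\PP(d(X,Y)=t)$. Write $X_{>i}=(X_{i+1},\ldots,X_m)$ and $Y_{<i}=(Y_1,\ldots,Y_{i-1})$. For $0<\alpha<1$ define the random sets
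\[
 S_i=\{a:\PP(X_i=a\mid X_{>i})\ge\alpha\},\qquad
 T_i=\{b:\PP(Y_i=b\mid Y_{<i})\ge\alpha\}.
\]
Fix a positive integer $\gamma$. Call the index $i$ \emph{active} if $X_i\in S_i$, $Y_i\in T_i$ and $\gamma\in\Lambda(S_i,T_i)$.

\begin{lemma}\label{lem:switch}
Let $0<\sigma<1$. There are $\beta,c_0\in(0,1)$, depending only on $p,M,\gamma,\alpha,\sigma$, with the following property for large $m$. Suppose that
\begin{equation}\label{eq:active}
 \PP(\text{fewer than $\sigma m$ indices are active})\le e^{-\sigma m}.
\end{equation}
Then $P_{t+\gamma}\ge c_0P_t$ and $P_{t-\gamma}\ge c_0P_t$ whenever $P_t\ge e^{-\beta m}$.
\end{lemma}

\begin{proof}
Fix $i$ and condition on $H_i=(X_{>i},Y_{<i})$, which determines $S_i$ and $T_i$. Put
\[
 R=\sum_{l<i}\phi(X_l,Y_l),\qquad R'=\sum_{l>i}\phi(X_l,Y_l).
\]
Given $H_i$, the pair $(X_i,R)$ is a function of $X$ and the pair $(Y_i,R')$ is a function of $Y$. So these pairs are conditionally independent. Let $\mu$ and $\nu$ be the conditional laws of $X_i$ and $Y_i$, and put
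\[
 f(a,r)=\PP(R=r\mid H_i,X_i=a),\qquad g(b,r')=\PP(R'=r'\mid H_i,Y_i=b).
\]
Form a bipartite graph with sides $S_i\times\Z$ and $T_i\times\Z$. Join $(a,r)$ to $(b,r')$ if $r+\phi(a,b)+r'=t$, and give this edge the weight $\mu(a)f(a,r)\nu(b)g(b,r')$. Every degree is at most $M$. Call a vertex on the first side \emph{rough} if the value of $g$ at one of its neighbours is more than twice its value at another. Define rough vertices on the second side in the same way, using $f$.

\medskip\noindent\textbf{Switching away from rough vertices.}
Suppose that $\gamma\in\Lambda(S_i,T_i)$. A walk of length four from $(a,r)$ through the letters $b,a',b',a$ adds the corresponding mixed difference to $r$. There are finitely many possibilities for $S_i$, $T_i$ and $a$. So there is $k=k(p,M,\gamma)$ such that every $(a,r)$ is joined to $(a,r+\gamma)$ and to $(a,r-\gamma)$ by walks of length at most $k$.

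Let $E_0$ be the set of edges with a rough endpoint, and let $E_l$ consist of $E_{l-1}$ and all edges adjacent to it. An edge of $E_l\setminus E_{l-1}$ has no rough endpoint, so its weight is at most $2/\alpha$ times that of an adjacent edge of $E_{l-1}$. Hence the weight of $E_k$ is at most $C=(1+4M/\alpha)^k$ times the weight of $E_0$. If an edge at $(a,r)$ is not in $E_k$, then the walks above meet no rough vertex, and so $f(a,r\pm\gamma)\ge2^{-k}f(a,r)$.

Replacing $r$ by $r\pm\gamma$ sends distinct edges to distinct outcomes with $d(X,Y)=t\pm\gamma$. Let $\mathcal A_i$ be the event that $i$ is active. Let $\mathcal B_i$ be the event that $i$ is active and at least one of the vertices $(X_i,R)$ and $(Y_i,R')$ is rough. Write $\PP'$ for $\PP$ conditioned on $d(X,Y)=t$. Summing over the edges outside $E_k$ and averaging over $H_i$, we obtain
\begin{equation}\label{eq:switch}
 P_{t\pm\gamma}\ge2^{-k}\bigl(\PP'(\mathcal A_i)-C\,\PP'(\mathcal B_i)\bigr)P_t.
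\end{equation}
The values of $H_i$ with $\gamma\notin\Lambda(S_i,T_i)$ contribute nothing to the right side.

\medskip\noindent\textbf{Rough vertices are rare.}
Under $\PP'$, the law $\nu'$ of $Y_i$ given $X$ and $Y_{<i}$ is proportional to
\[
 \nu(b)\,g\bigl(b,\ t-R-\phi(X_i,b)\bigr).
\]
If $(X_i,R)$ is a rough vertex, then the ratio $\nu'(b)/\nu(b)$ lies outside $[2/3,4/3]$ for some $b\in T_i$. The total variation distance between $\nu'$ and $\nu$ is then at least $\alpha/3$. By Pinsker's inequality, the relative entropy of $\nu'$ with respect to $\nu$ is at least $2\alpha^2/9$.

By the chain rule, the $\PP'$-expectations of these relative entropies, summed over $i$, are at most the relative entropy of $\PP'$ with respect to $\PP$. The latter is $\log(1/P_t)\le\beta m$. The same argument applies to $(Y_i,R')$, with the coordinates of $X$ revealed in decreasing order after all of $Y$. Therefore
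\[
 \sum_i\PP'(\mathcal B_i)\le9\beta m/\alpha^2.
\]
Take $\beta=\sigma\alpha^2/(36C)$. As $\beta\le\sigma/2$, condition~\eqref{eq:active} gives $\sum_i\PP'(\mathcal A_i)\ge\sigma m/2$ for large $m$. For some $i$ the bracket in~\eqref{eq:switch} is thus at least $\sigma/4$, and we may take $c_0=2^{-k}\sigma/4$.
\end{proof}

\subsection{Active indices for regular sets}

We now fix the constants of Theorem~\ref{thm:exact}. Put $K_1=(4K)^{10}$ and $\eps_0=1/(40K_1)$. By Szemer\'edi's theorem~\cite{Szemeredi}, there is $W$ such that every subset of density at least $1/(2K_1)$ in an interval of $W$ integers contains a nonconstant arithmetic progression with $p+1$ terms. Choose $\Gamma$ so that
\begin{equation}\label{eq:Gamma}
 2\,p!\,(W!)^p\mid\Gamma,\qquad\Gamma\ge8K_1,\qquad2K(2/\Gamma)^{\eps_0}\le1/2.
\end{equation}
Consider the functions $\omega_k(v)=e^{2\pi ikv^p/\Gamma}$ on $\Z/\Gamma\Z$, for $k\in I_\Gamma$. If $\omega_k$ is not a character, then all its normalized Fourier coefficients have modulus less than $1$. Let $q_0<1$ be a common upper bound for these moduli. Choose $0<\zeta\le\eps_0/2$ with $e^\zeta q_0<1$. Given $M$, choose $\alpha>0$ with $2(M\alpha)^{\eps_0}\le1/2$. Finally, put $\gamma=\Gamma$ if $p$ is even and $\gamma=2$ if $p$ is odd.

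\begin{lemma}\label{lem:active}
Let $X,Y$ be independent and uniform on $(K,\zeta)$-regular subsets of $I_M^m$. For large $m$, condition~\eqref{eq:active} holds with $\sigma=\eps_0/3$.
\end{lemma}

\begin{proof}
Suppose that sets $B_i\subseteq I_M$ are determined by $X_{>i}$ and have size at most $\tau M$, where $\tau\le1$. Then
\begin{equation}\label{eq:count}
 \PP(X_i\in B_i\text{ for at least $\eps m$ indices})\le(2K\tau^\eps)^m.
\end{equation}
Indeed, after choosing the set of these indices, we can build such a vector from right to left in at most $M^m\tau^{\eps m}$ ways.

Apply~\eqref{eq:count} with $B_i=S_i$ when $|S_i|<M/K_1$, and $B_i=\varnothing$ otherwise. Except with probability $2^{-m}$, fewer than $m/10$ indices have both $X_i\in S_i$ and $|S_i|<M/K_1$. Also $\PP(X_i\notin S_i\mid X_{>i})\le M\alpha$. So, except with probability $2^m(M\alpha)^{\eps_0m}\le2^{-m}$, fewer than $\eps_0m$ indices have $X_i\notin S_i$. Call $i$ \emph{dense for $X$} if $X_i\in S_i$ and $|S_i|\ge M/K_1$. Outside the two exceptional events, at least $4m/5$ indices are dense for $X$. The same statements hold for $Y$ and the sets $T_i$.

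For $a,a'\in S_i$, the group $\Lambda(S_i,T_i)$ contains every difference of two values of $\phi(a,\cdot)-\phi(a',\cdot)$ on $T_i$. It therefore contains every finite difference of positive order of this function along a progression in $T_i$.

\medskip\noindent\textbf{Even $p$.}
Except with probability $4\cdot2^{-m}$, at least $3m/5$ indices are dense for both $X$ and $Y$. Take such an index, and split $I_M$ into intervals of length $W$. We find distinct $a,a'\in S_i$ with $|a-a'|<W$, and a progression in $T_i$ with $p+1$ terms and difference $0<g<W$. The polynomial $(a-y)^p-(a'-y)^p$ has degree $p-1\ge1$ in $y$. Its $(p-1)$th difference with step $g$ is $\pm p!\,(a-a')g^{p-1}$, which divides $\Gamma$. Hence $i$ is active.

\medskip\noindent\textbf{Odd $p$.}
Split $I_M$ into $\Gamma$ \emph{segments} according to the first digit. Call an element $a$ of a set $S$ \emph{inner} if $S$ has elements congruent to $a$ modulo $\Gamma$ in both an earlier and a later segment. Each label belongs to $M/\Gamma^2$ integers, so any set has at most $2M/\Gamma$ elements that are not inner. By~\eqref{eq:count} and~\eqref{eq:Gamma}, except with probability $2^{-m}$, there are fewer than $\eps_0m$ indices at which $X_i$ is a non-inner element of $S_i$.

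Fix a value of $Y$ with at least $4m/5$ dense indices, and let $i$ be one of them. Call $b\in T_i$ \emph{good} if it is inner and $T_i$ has density at least $1/(2K_1)$ in its segment. The number of good elements is at least
\[
 \frac M{K_1}-\frac M{2K_1}-\frac{2M}\Gamma\ge\frac M{4K_1},
\]
so they have at least $\Gamma^2/(4K_1)$ different labels. Call $i$ \emph{matched} if some good $b\in T_i$ lies in the same segment as $X_i$ and satisfies $X_i\equiv b+1\pmod\Gamma$. This depends only on the label of $X_i$.

If the label word of $X$ were uniform, the dense indices would be matched independently, and the expected number of matched ones would be at least $8\eps_0m$. By Chernoff's bound, there would be fewer than $4\eps_0m$ with probability at most $e^{-\eps_0m}$. Regularity multiplies this bound by at most $e^{\zeta m}\le e^{\eps_0m/2}$. Thus, except with probability $5\cdot2^{-m}+e^{-\eps_0m/2}$, there are at least $2\eps_0m$ matched indices at which $X_i$ is an inner element of $S_i$. It remains to show that they are active.

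Let $a=X_i$, and let $b$ be as in the definition of a matched index. Since both are inner, there are $a^-,a^+\in S_i$ congruent to $a$ and $b^-,b^+\in T_i$ congruent to $b$. Here $a^-,b^-$ lie in earlier segments and $a^+,b^+$ in later ones. On the segment of $b$,
\[
 \phi(a^+,y)-\phi(a^-,y)=(a^+-y)^p-(y-a^-)^p
\]
is a polynomial of degree $p$ with leading coefficient $-2$. In this segment $T_i$ contains a progression with $p+1$ terms and difference $0<g<W$. Taking the $p$th difference gives $2\,p!\,g^p\in\Lambda(S_i,T_i)$, and hence $\Gamma\in\Lambda(S_i,T_i)$.

If $a<b$, then $b^-<a<b<a^+$. Modulo $\Gamma$, we have $\phi(a,b)\equiv-1$, while $\phi(a,b^-)$, $\phi(a^+,b)$ and $\phi(a^+,b^-)$ are all congruent to $1$. The mixed difference of these four letters is therefore congruent to $-2$. If $b<a$, the letters $a^-<b<a<b^+$ similarly give a mixed difference congruent to $2$. In both cases $2\in\Lambda(S_i,T_i)$, so $i$ is active.
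\end{proof}

\subsection{Proof of the block theorem}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Lemmas~\ref{lem:switch} and~\ref{lem:active} give $\beta$ and $c_0$. Choose $\eta>0$ with $c_0^{2\eta}\ge e^{-\beta/2}$. It suffices to find $t'$ such that
\begin{equation}\label{eq:start}
 t'\equiv t\pmod\gamma,\qquad|t'-t|\le2\eta m,\qquad P_{t'}\ge\theta'/m,
\end{equation}
where $\theta'>0$ does not depend on $m$. Indeed, we can then move from $t'$ to $t$ in at most $2\eta m$ steps of length $\gamma$. By Lemma~\ref{lem:switch} and induction, the probability stays at least $(\theta'/m)e^{-\beta m/2}\ge e^{-\beta m}$ throughout. Thus $P_t>0$.

Write $d=d(X,Y)$. If $p$ is odd, then $d\equiv\sum_i(X_i+Y_i)\equiv0\pmod2$, and~\eqref{eq:start} follows from the pigeonhole principle.

Suppose that $p$ is even. Put $w=(d-t)/m$. Then $|w|<B$ for a constant $B>2\eta$ depending only on $p,M,\eta$. For a sufficiently large integer $l$, independent of $m$, the polynomial
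\[
 \psi(w)=\left(\frac{B^2-w^2}{B^2-\eta^2}\right)^l
\]
is nonnegative on $[-B,B]$, at least $1$ for $|w|\le\eta$, and at most $\theta/(2\Gamma)$ for $2\eta\le|w|\le B$. We expand
\[
 \one_{\Gamma\mid d}=\frac1\Gamma\sum_{k\in I_\Gamma}\prod_{i=1}^m\omega_k(X_i-Y_i).
\]
If $\omega_k$ is a character, as it is for $k=0$, then it is an even function and so equals $v\mapsto(\pm1)^v$. By the parity assumption, its product is identically $1$.

Let $\omega_k$ not be a character, and let $f,g$ be functions of modulus at most $1$. For $r\in(\Z/\Gamma\Z)^m$ put $\tilde f(r)=\Gamma^m\,\E[f(X)\one_{X\equiv r}]$, and define $\tilde g$ similarly. Take norms with respect to the uniform probability measure on $(\Z/\Gamma\Z)^m$. Regularity gives $\|\tilde f\|_2^2\le\|\tilde f\|_\infty\|\tilde f\|_1\le e^{\zeta m}$, and likewise for $\tilde g$. Convolution with $\omega_k^{\otimes m}$ has norm at most $q_0^m$. Hence
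\[
 \Bigl|\E\,f(X)g(Y)\prod_i\omega_k(X_i-Y_i)\Bigr|\le(e^\zeta q_0)^m=o(1).
\]
As in~\eqref{eq:product}, $\psi(w)$ is a linear combination of such products $f(X)g(Y)$, and the sum of the absolute values of its coefficients is bounded independently of $m$. Consequently
\[
 \E\bigl[\psi(w)\one_{\Gamma\mid d}\bigr]\ge\frac1\Gamma\,\E\psi(w)-o(1)\ge\frac\theta\Gamma-o(1).
\]
The range $|w|>2\eta$ contributes at most $\theta/(2\Gamma)$, and $\psi$ is bounded on $[-B,B]$. So the probability that $\Gamma\mid d$ and $|w|\le2\eta$ is bounded away from zero. The pigeonhole principle again gives~\eqref{eq:start}.
\end{proof}

\part{Applications}

\section{Geometric consequences}

\subsection{The Nelson--Hadwiger problem in \texorpdfstring{$\ell_p^N$}{lp}}

We split the coordinates into a main part and a small block. A density increment finds a scale on the block at which many fibres are regular. Theorem~\ref{thm:approx} then selects two of these fibres, and Theorem~\ref{thm:exact} finds the required points in them.

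\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $0<\eps<1$ and $\kappa$ with $(1+2\eps)\log c<\kappa<\log2$. Take $L,h$ from Theorem~\ref{thm:approx}. Put $K=e^{2\kappa/\eps}$ and take $\Gamma,\zeta$ from Theorem~\ref{thm:exact}. Choose an integer $J\ge(2/\zeta)\log K$, and put
\[
 G=\Gamma^{2J+1},\qquad M_j=G/\Gamma^{2j}\quad(0\le j\le J).
\]
Let $\eta$ be the least of the constants given by Theorem~\ref{thm:exact} for $M_0,\ldots,M_{J-1}$. None of these choices depends on $N$.

Write $N=n+m$ with $n=\lfloor N/(1+\eps)\rfloor$, so that $m/n\to\eps$, and put $\delta=c^{-N}$. For large $N$,
\begin{equation}\label{eq:delta}
 \delta/(8J)\ge e^{-\kappa n},\qquad\delta/(16J)\ge K^{-m}.
\end{equation}
Define
\[
 \mathcal V_0=\{(Gx,z):x\in I_{Lh}^n,\ z\in I_G^m\},\qquad
 H=\lceil hn^{1/p}\rceil,\qquad\mathcal V=(GH)^{-1}\mathcal V_0.
\]
Let $A\subseteq\mathcal V_0$ satisfy $|A|\ge\delta|\mathcal V_0|$. We must find two points of $A$ with $d=(GH)^p$.

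\medskip\noindent\textbf{Regular fibres.}
Put $A_x=\{z:(Gx,z)\in A\}$. A \emph{box of level $j$} is obtained from $I_G^m$ by fixing the first $j$ and the last $j$ base-$\Gamma$ digits of every coordinate. It has the form $w+\Gamma^jI_{M_j}^m$, and we identify it with $I_{M_j}^m$. For $j<J$ it splits into $\Gamma^{2m}$ boxes of level $j+1$, its \emph{children}, one for each label word.

Let $B$ be a box of level less than $J$ in which $A_x$ has density at least $\delta/2$. Call a child of $B$ \emph{light} if the density of $A_x$ in it is at most $e^{\zeta m/2}$ times the density of $A_x$ in $B$. Let $U(x,B)$ be the part of $A_x$ in the light children of $B$.

At least half of the points of $A$ lie in fibres of density at least $\delta/2$. For such a point, follow the boxes containing it from level $0$ to level $J$. Since $(\delta/2)e^{J\zeta m/2}>1$, one of the steps leads to a light child. Taking the first such step shows that the point belongs to one of the sets $U(x,B)$.

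Discard the sets with $|U(x,B)|<|A_x\cap B|/(4J)$. On each level they contain at most $|A|/(4J)$ points in all, so the remaining sets still cover at least $|A|/4$ points. For some level $j$, the remaining sets of that level cover at least $\delta|\mathcal V_0|/(4J)$ points. By averaging, there is a box $B=w+\Gamma^jI_{M_j}^m$ for which $U(x,B)$ remains for a proportion at least $\delta/(4J)$ of all $x$.

In each of these sets, keep the vectors whose coordinate sum has the more frequent parity. Then keep those $x$ for which this parity is the more frequent one. We obtain $A'\subseteq I_{Lh}^n$ of density at least $\delta/(8J)$, and sets $U_x\subseteq I_{M_j}^m$ for $x\in A'$, all of the same parity, with
\[
 w+\Gamma^jU_x\subseteq A_x,\qquad
 |U_x|\ge\frac{|A_x\cap B|}{8J}\ge\frac\delta{16J}M_j^m.
\]
Each label word belongs to at most $e^{\zeta m/2}\Gamma^{-2m}|A_x\cap B|\le8Je^{\zeta m/2}\Gamma^{-2m}|U_x|$ vectors of $U_x$. Together with~\eqref{eq:delta}, this shows that every $U_x$ is $(K,\zeta)$-regular for large $N$.

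\medskip\noindent\textbf{The unit distance.}
Apply Theorem~\ref{thm:approx} to $h^{-1}A'$, with $\Omega=(Gh)^{-1}I_G$ and with $\eps\eta/(3(Gh)^p)$ in place of $\eta$. To the point $h^{-1}x$ assign the uniform distribution on $\Gamma^j(Gh)^{-1}U_x$. The density hypothesis holds by~\eqref{eq:delta}. We obtain $x,y\in A'$ such that independent uniform $X\in U_x$ and $Y\in U_y$ satisfy
\[
 \bigl|d(X,Y)-(G/\Gamma^j)^p(h^pn-d(x,y))\bigr|\le\eps\eta n/3
\]
with probability at least a constant $\theta>0$. Put
\[
 t=(G/\Gamma^j)^p\bigl(H^p-d(x,y)\bigr).
\]
This is a multiple of $\Gamma$. Since $H^p-h^pn=o(n)$, we have $\PP(|d(X,Y)-t|\le\eta m)\ge\theta$ for large $N$. Theorem~\ref{thm:exact} gives $u\in U_x$ and $v\in U_y$ with $d(u,v)=t$. The points $(Gx,w+\Gamma^ju)$ and $(Gy,w+\Gamma^jv)$ lie in $A$, and for them
\[
 d=G^pd(x,y)+\Gamma^{jp}t=(GH)^p.
\]
This proves the first assertion. A proper colouring of $\mathcal V$ therefore needs more than $c^N$ colours, and $c<2$ was arbitrary.
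\end{proof}

The theorem bounds the independence ratio of a finite graph on rational points. Hence the same lower bound holds for the fractional chromatic number and for colourings of $\Q^N$. Averaging over translates of $\mathcal V$ also shows that a measurable subset of $\ell_p^N$ avoiding distance one has upper density at most $(2+o(1))^{-N}$. Table~\ref{tab:bases} compares the bases.

\begin{table}[htbp]
\centering
\begin{tabular}{ccc}\toprule
$p$ & Earlier base & Theorem~\ref{thm:main}\\\midrule
$1$ & $1.365$~\cite{Rai04} & $2$\\
$2$ & $2$~\cite{Davies} & $2$\\
$3,4,5,\ldots$ & $1.207$~\cite{FW} & $2$\\\bottomrule
\end{tabular}
\caption{Lower bounds for $\underline b_p$.}
\label{tab:bases}
\end{table}

\subsection{Sharpness for large \texorpdfstring{$p$}{p}}

That $\limsup_{p\to\infty}\overline b_p\le2$ is due to Kupavskii~\cite{Kup}. For completeness we include a short argument with an explicit error term.

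\begin{proof}[Proof of Corollary~\ref{cor:limit}]
The lower bound is Theorem~\ref{thm:main}. For the upper bound, rescale so that the forbidden value is $d=n$. Colour $\Z^n$ greedily so that distinct points with $d(v,v')\le n/p$ have different colours. The number of colours is at most
\[
 \#\Bigl\{v\in\Z^n:\sum_i|v_i|\le n/p\Bigr\}
 \le p^{n/p}\Bigl(\sum_{k\in\Z}p^{-|k|}\Bigr)^n
 =\left(p^{1/p}\,\frac{p+1}{p-1}\right)^n.
\]
Fix a rational $g\ge p^{1/p}$, and give the cube $(1+g)v+[0,1)^n$ the colour of $v$. Two points of one cube have $d<n$. Two points of different cubes of the same colour have $d\ge g^pd(v,v')>n$. So the union of these cubes is properly coloured.

Write $1+g=a/b$ with positive integers $a,b$. The torus $(\R/(1+g)\Z)^n$ consists of $a^n$ cells of side $1/b$. A random translate of $[0,1)^n$ by a vector of $b^{-1}\Z^n$ covers a given cell with probability $(1+g)^{-n}$. Hence $O(n(1+g)^n)$ translates of the coloured set cover $\R^n$. Use a fresh palette for each translate, and let $g$ decrease to $p^{1/p}$. This gives
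\[
 \overline b_p\le(1+p^{1/p})\,p^{1/p}\,\frac{p+1}{p-1}=2+O\!\left(\frac{\log p}p\right).\qedhere
\]
\end{proof}

\subsection{An interval of forbidden distances}

Integrality of $p$ was used only to make the distance exact.

\begin{corollary}\label{cor:interval}
Let $p\ge1$ be real and let $\eta>0$ be fixed. A colouring of $\ell_p^n$ with no monochromatic pair at a distance in $[1,1+\eta]$ uses at least $(2+o(1))^n$ colours.
\end{corollary}

\begin{proof}
Fix $0<\kappa<\log2$ and $\eta'>0$ with $(1+\eta')/(1-\eta')=(1+\eta)^p$. Rescale so that the forbidden values of $d$ form the interval $[(1-\eta')n,(1+\eta')n]$. For large $n$, Theorem~\ref{thm:approx} with $m=0$ shows that every colour class has fewer than $e^{-\kappa n}|Q|^n$ points in $Q^n$.
\end{proof}

For general norms, the theorem of Alon, Buci\'c and Davies~\cite{ABD} shows that forbidding a single distance can require very few colours. We do not know whether Theorem~\ref{thm:main} holds for non-integer $p$.

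\end{document}
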